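\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mdframed,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\negl}{\mathsf{negl}}
\newcommand{\err}{\mathsf{err}_Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Deterministic $(\Delta+1)$-Coloring in a Constant Number of Semi-Streaming Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to partition an $n$-vertex graph of maximum degree $\Delta$ into $\Delta+1$ independent sets when its edges arrive in a stream and only $\Ot(n)=n\cdot\poly\log n$ bits of memory are available.

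\smallskip
With randomness, one pass is enough. Without it, one pass cannot even guarantee a single independent set much larger than $n/\Delta^2$. The best published deterministic algorithms take $O(\log\Delta\log\log\Delta)$ passes for $\Delta+1$ colors and $O(\sqrt{\log\Delta})$ passes for $O(\Delta)$ colors.

\smallskip
We give a deterministic semi-streaming algorithm that finds a $(\Delta+1)$-coloring in $O(1)$ passes. This determines the deterministic pass complexity of the problem up to a constant factor.
\end{abstract}

\section{Introduction}
Every $n$-vertex graph of maximum degree $\Delta$ has an independent set of size at least $n/(\Delta+1)$. The greedy algorithm proves more: it partitions the vertices into $\Delta+1$ independent sets. We ask for such a partition, a $(\Delta+1)$-coloring, in the semi-streaming model~\cite{FKMSZ}. Here an algorithm reads the edges in an arbitrary order, in one or more passes, and keeps $\Ot(n)$ bits.

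For randomized algorithms, Assadi, Chen and Khanna~\cite{ACK} showed that one pass suffices. Deterministic one-pass algorithms are far weaker. Assadi, Chen and Sun~\cite{ACS} proved that they need $\exp(\Delta^{\Omega(1)})$ colors. Ye~\cite{Ye} proved that they cannot find even one color class of the right size: the best they can guarantee is an independent set of size $\Ot(n/\Delta^2)$.

It is therefore natural to measure the value of randomness in passes. Deterministically, $O(\Delta^2)$ colors are possible in two passes and $O(\Delta)$ colors in $O(\log\Delta)$ passes~\cite{ACS}. Assadi, Chakrabarti, Ghosh and Stoeckl~\cite{ACGS} reached $\Delta+1$ colors in $O(\log\Delta\log\log\Delta)$ passes. Recently, Chechik, Chen and Zhang~\cite{CCZ} obtained $(1+\eta)\Delta$ colors in $O(\sqrt{\log\Delta})$ passes for constant $\eta>0$, and asked how few passes are possible, both for $O(\Delta)$ and for $\Delta+1$ colors. The strongest form of their question is the following:
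\begin{quote}\centering\itshape
Can a deterministic semi-streaming algorithm find a $(\Delta+1)$-coloring in a number of passes that does not grow with the graph?
\end{quote}

\subsection{Our Contributions}
We show that it can.

\begin{mdframed}
\begin{result}\label{res}
There is a deterministic semi-streaming algorithm that computes a $(\Delta+1)$-coloring of any graph of maximum degree $\Delta$ in $O(1)$ passes.
\end{result}
\end{mdframed}

The number of colors is optimal for cliques, and one pass is impossible by~\cite{ACS}. Thus the separations of~\cite{ACS,Ye} disappear after a constant number of passes. For instance, given any nonnegative vertex weights after the stream has ended, the heaviest color class is an independent set with at least a $1/(\Delta+1)$ fraction of the total weight.

Like these lower bounds, our result concerns memory and passes in insertion-only streams. The algorithm takes exponential time. Both the number of passes and the exponent hidden in $\Ot(n)$ are very large constants, which we have not optimized.

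\subsection{Our Techniques}
A deterministic algorithm can compare hash functions by counting their monochromatic edges~\cite{ACS}. This controls the average number of conflicts, but the conflicts may pile up on a set of vertices that is discovered only afterwards. Our basic tool (Section~\ref{sec:tools}) controls $2^{n/\Delta^{\Omega(1)}}$ weighted averages at once. The rest of the work is to arrange that every possible cause of failure is close to one of this many candidates. To do so, we give each vertex a list of hash values such that the conflict graph has few large eigenvalues. Its dense subgraphs then have short approximate descriptions, and the next hash function can be tested against all of them.

This idea first colors any ``thin'' set of vertices with few colors (Section~\ref{sec:thin}). A weighted version colors a graph with a number of colors that exceeds its spectral radius by only a $1+1/\poly\log n$ factor (Section~\ref{sec:spectral}). To reach $\Delta+1$ we must recover this loss. Hash classes save colors unless they induce almost disjoint cliques, which the input can arrange even when it has no large clique. We choose overlapping classes so that, if all of them look like cliques, these fit together into a real near-clique (Section~\ref{sec:gain}). Real near-cliques are colored by matching their vertices to colors (Sections~\ref{sec:dense} and~\ref{sec:main}). Throughout, we may set aside a polynomially small fraction of the vertices, since there is enough memory to color those at the end.

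\subsection{Related Works}
Treating near-cliques separately goes back to Reed~\cite{Reed}. Pairing up their non-adjacent vertices and then applying Hall's theorem follows~\cite{ACK}. Our last step combines the slack counters of~\cite{ACGS}, recursive palette splitting as in~\cite{CDP,CCZ}, and a partitioning argument of Lov\'asz~\cite{Lov}. We also borrow graph containers~\cite{KW}, the link between small-set expansion and few large eigenvalues~\cite{ABS}, the boosting proof of regularity~\cite{TTV}, the quadratic view of independent sets~\cite{MS}, and the random-order proof of the Caro--Wei bound.

Deterministic $(\Delta+1)$-coloring takes $O(1)$ rounds in the congested clique~\cite{CDP}, where the machines together hold the entire graph. For deterministic one-pass approximation of the \emph{maximum} independent set, see~\cite{Did}.

\section{Preliminaries}
\textbf{Notation.} Let $\Lambda=\lceil\log_2n\rceil$. We write $e(S,T)$ for the number of ordered pairs in $S\times T$ joined by an edge, counted with multiplicity, and $A_0$ for the adjacency matrix of the graph under discussion divided by $\Delta$. Norms are Euclidean or spectral. The value of $\Delta$ is computed in a first pass. Every procedure is deterministic and uses $\Ot(n)$ bits unless we say otherwise.

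\textbf{Mild and negligible quantities.} We use a small constant $\zeta>0$. A quantity is \emph{mild} if it is at most $\Delta^{O(\zeta)}$, and \emph{negligible}, written $\negl$, if it is at most $n\Delta^{-\Omega(1)}$. The hidden constants do not depend on $\zeta$. The proof contains finitely many such estimates, so we can choose $\zeta$ last, making every product of a mild and a negligible quantity that occurs negligible. If $\Delta\le\Lambda^{O(1)}$ we simply store the graph. Hence we assume that $n$ is large and that every polylogarithmic quantity is smaller than every fixed power of $\Delta$ that occurs.

A family of sets or functions is \emph{compact} if each member has a name of negligible length and can be evaluated from its name and the stored data. Combining a mild number of members of compact families gives another compact family.

\textbf{Postponing.} To \emph{postpone} a vertex is to ignore its edges from then on. It may continue to take part as an isolated vertex. At the very end we erase its color, restore its edges and color it properly.

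\textbf{Computation.} When we show that an $\Ot(n)$-bit object exists whose required properties refer only to stored data, the algorithm finds it by exhaustive search. These searches respect the memory bound. In particular, entries of polynomials in a stored matrix, and determinants, can be computed in polylogarithmic space~\cite{Cook}.

\begin{proposition}[McDiarmid and Chernoff bounds; see~\cite{DP}]\label{tail}
If changing the $i$th of several independent variables changes $X$ by at most $c_i$, then $\Pr(|X-\E X|\ge y)\le2\exp(-2y^2/\sum_ic_i^2)$. If $X$ is a sum of independent variables in $[0,1]$, $\mu_L\le\E X\le\mu_H$ and $0<\eps\le1$, then $\Pr(X\ge(1+\eps)\mu_H)\le e^{-\eps^2\mu_H/3}$ and $\Pr(X\le(1-\eps)\mu_L)\le e^{-\eps^2\mu_L/2}$.
\end{proposition}

\subsection{Two Deterministic Summaries}
\begin{proposition}[cf.~\cite{CM,BCEG}]\label{summary}
Consider a stream of $\poly(n)$ items with nonnegative weights of total at most $W$, where $1\le W\le\poly(n)$, and a family $\mathcal F$ of functions from items to $[-1,1]$. In one pass we can keep $\Ot(\eta^{-2}\log(2|\mathcal F|))$ reweighted items that preserve the weighted sum of every function in $\mathcal F$ within $\eta W$, for any $\eta\ge1/n$.
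\end{proposition}
\begin{proof}
Round the weights finely and split the items into $N=\poly(n)$ unit copies. Keep a buffer of size $s$ for each weight $2^j$. When one fills, pair up its items and promote one of each pair. By Proposition~\ref{tail}, some choice changes every sum by $O(2^j\sqrt{s\log(2|\mathcal F|)})$. This happens at most $N/(2^js)$ times for each $j$, so the total error is $O(N\log N\sqrt{\log(2|\mathcal F|)/s})$ units.
\end{proof}

\begin{proposition}[\cite{BSS}; see~\cite{McG}]\label{sparsifier}
For a multigraph of maximum degree at most $2\Delta$ on a set $Y$, one pass and $\Ot(|Y|/\delta^2)$ bits suffice to store a symmetric matrix $\hat A$ with $\|\hat A-A_0\|\le\delta$.
\end{proposition}
This is the normalized adjacency matrix of a $(1\pm\delta/6)$ spectral sparsifier built by merge-and-reduce. Its Laplacian is within $4\delta\Delta/6$ of the true one, and its degrees are within $2\delta\Delta/6$.

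\section{Removing Randomness from Hashing}\label{sec:tools}
In this section and Section~\ref{sec:thinsub}, we allow multigraphs with degrees at most $2\Delta$ and multiplicities at most $4$.

\subsection{Testing Many Averages at Once}
We describe a random experiment abstractly. Each vertex owns a mild number of \emph{agents}, and each agent receives a \emph{position} in $[k]$. Up to $O(n)$ agents, possibly including dummies, may be grouped into disjoint \emph{blocks} of size $k$, within which positions must be distinct.

Each edge generates a mild number of \emph{items}. An item $z$ involves an agent of one endpoint, or one agent of each endpoint, not in a common block. Its \emph{cost} $f_z\in[0,\poly(n)]$ is a known function of their positions, with mean $\bar f_z$ under independent uniform positions. A \emph{test} assigns a coefficient $\tau(z)\in[-1,1]$ to every possible item.

\begin{lemma}\label{hash}
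Suppose $k\le2\Delta$ has only mild prime factors and $\frac1n\sum_z\bar f_z$ is mild. Given a compact family of tests, in $O(1)$ passes we can find positions and a vertex set $Z$ of negligible size such that every test satisfies
\[\Big|\sum_z\tau(z)(\tilde f_z-\bar f_z)\Big|\le\negl.\]
Here $\tilde f_z$ is the actual cost of $z$, unless $z$ involves an agent owned by $Z$. In that case it is the average of $f_z$ over a set of positions that depends only on the agents involved.
\end{lemma}
\begin{proof}
Add the constant test $1$, and let all names have at most $p=\lceil n\Delta^{-a}\rceil$ bits, where $a\le1/2$. Write $k=k_1\cdots k_r$ with every $k_j\le\Delta^{a/20}$ and all but the last at least $\Delta^{a/40}$. Then $r=O(1)$. View positions as strings of $r$ digits, and start from any admissible positions.

Stage $j$ fixes digit $j$. Group the agents of a block whose positions differ only in this digit, and let other agents form singleton groups. We will add a shift modulo $k_j$ to digit $j$ in each group, which keeps positions distinct within blocks. Let $f_z^j$ be the mean of $f_z$ given the first $j$ digits. Note that $0\le f_z^j\le k_j^2f_z^{j-1}$.

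In a first pass, sum $f_z^{j-1}$ over the unfrozen items involving each vertex. Vertices whose sum exceeds $\Delta^{a/4}$ join $Z$, and their items are \emph{frozen} at their current values. By the constant test in earlier stages, the total value of all items is $n$ times a mild factor. So negligibly many vertices join.

For independent uniform shifts, $X_\tau=\sum_{z\text{ unfrozen}}\tau(z)(f_z^j-f_z^{j-1})$ has mean zero. The shift of group $i$ affects it by at most $c_i$, defined as $k_j^2$ times the value of the unfrozen items meeting the group. Thus $c_i\le k_j^3\Delta^{a/4}$, and $\Sigma=\sum_ic_i^2$ is at most $n\Delta^{a/2}$ times a mild factor. Integrating Proposition~\ref{tail} gives $\E X_\tau^{2p}\le2(p\Sigma/2)^p$. This moment is the same for $4p$-wise independent uniform shifts, which have seeds of $\Ot(p)$ bits (use polynomials over a field for each prime power dividing $k_j$). By Markov's inequality and a union bound, all but an $o(1)$ fraction of seeds satisfy $|X_\tau|\le\sqrt{2p\Sigma}=\negl$ for all $\tau$.

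In a second pass, apply Proposition~\ref{summary} with weights $f_z^{j-1}$, accuracy $\eta=\Delta^{-a/4}$, and one function $\tau(z)(f_z^j-f_z^{j-1})/(k_j^2f_z^{j-1})$ for each test and seed. This takes $\Ot(p/\eta^2)=\Ot(n)$ bits and estimates every $X_\tau$, for every seed, with negligible error. Choose the seed whose largest absolute estimate is smallest. Summing over the stages proves the lemma.
\end{proof}

We always postpone $Z$. Consequently, \emph{for every nonnegative test, the actual cost on the remaining edges is at most the mean plus $\negl$}. We say that the positions are \emph{tested} against the family.

\subsection{Short Descriptions of Dense Sets}
\begin{definition}
A \emph{$\delta$-net} for a matrix $A$ is a compact family of vectors that contains, for every $x$ with entries in $[0,1]$, a vector $g$ with $\|Ax-g\|\le\delta\|x\|+\sqrt{\negl}$.
\end{definition}

\begin{lemma}\label{net}
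Let $t\ge1$ and $1/\delta\ge2$ be mild.
\begin{enumerate}[label=(\alph*),nosep]
\item A stored symmetric matrix $A$ with $\|A\|\le t$ and negligibly many eigenvalues outside $[-\delta/2,\delta/2]$ has a $\delta$-net.
\item For the graph on a set $Y$, one pass and $\Ot(n+|Y|/\delta^2)$ bits give a $\delta$-net for $A_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $N=\lceil40\Lambda t^2/\delta^2\rceil$ and $q(y)=\Pr\big(\mathrm{Bin}(N,y^2/t^2)\ge N\delta^2/(2t^2)\big)$. This polynomial maps $[-t,t]$ into $[0,1]$. It is at most $1/n$ for $|y|\le\delta/2$ and at least $1-1/n$ for $|y|\ge\delta$. So $B=Aq(A)$ satisfies $\|A-B\|\le\delta$ and $\|B\|_F^2\le n\Delta^{-a}$ for a constant $a>0$.

Put each $v$ in a set $T$ independently with probability $\pi x_v$, where $\pi=1/\lceil\Delta^{a/2}\rceil$. Then $\E|T|\le\pi n$ and $\E\|\pi^{-1}B\one_T-Bx\|^2\le\|B\|_F^2/\pi$. Some $T$ is within a factor $3$ of both bounds. Hence the vectors $\pi^{-1}B\one_T$ with $|T|\le3\pi n$ form a net.

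(b) Store $\hat A$ within $\delta/8$ of $A_0$. Since $\|A_0\|_F^2\le8n/\Delta$, negligibly many eigenvalues of $A_0$ exceed $\delta/8$ in absolute value. By Weyl's inequality, (a) applies to $\hat A$ with parameter $\delta/2$.
\end{proof}

\begin{lemma}\label{container}
Let $\|A\|\le t$, with $t$ and $\delta$ as above. For $\theta>0$ and $g$ in a $\delta$-net for $A$, call $\{v:g_v\ge\theta/2\}$ a \emph{container}. If $(A\one_S)_v\ge\theta$ for all $v\in S$, then either $|S|$ is negligible or some container $C$ satisfies
\[|C|\le16t^2\theta^{-2}|S|\qquad\text{and}\qquad|S\setminus C|\le16\delta^2\theta^{-2}|S|.\]
\end{lemma}
\begin{proof}
Unless $|S|$ is negligible, some $g$ has $\|A\one_S-g\|\le2\delta\sqrt{|S|}$, and so $\|g\|\le2t\sqrt{|S|}$. Each vertex of $C$ contributes at least $\theta^2/4$ to $\|g\|^2$. Each vertex of $S\setminus C$ contributes as much to $\|A\one_S-g\|^2$.
\end{proof}

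\subsection{Lists with Few Large Eigenvalues}
For a mild integer $t\ge\Lambda$, let $\ell=t^{40}$ and choose a power of two $k$ with $D=\Delta/k\in[\ell^2,2\ell^2)$. A \emph{$t$-system} on $Y$ consists of maps $h_1,\dots,h_\ell:Y\to[k]$. An \emph{$i$-conflict} is an edge whose endpoints agree under $h_i$. A vertex is \emph{light} if it has at most $t\ell D$ conflicts in total, which one counter can check.

For a set $F$ of light vertices, we can store all conflicts inside $F$ in $\Ot(|F|t^{122})$ bits. Index $i$ is \emph{usable} for $v\in F$ if $v$ has at most $t^2D$ stored $i$-conflicts. At least $(1-1/t)\ell$ indices are usable for each $v$. Let $H_i$ be the adjacency matrix of the stored $i$-conflicts for which $i$ is usable at both endpoints, and put $A_F=\frac1{\ell D}\sum_iH_i$. Its row sums are at most $t$, so $\|A_F\|\le t$.

\begin{lemma}\label{system}
Given compact families of sets $C\subseteq Y$ and vectors $x\in[0,1]^Y$, in $O(1)$ passes we can compute a $t$-system such that at most $2|C|/t+\negl$ vertices of each $C$ are not light. Moreover, for every set $F$ of light vertices, each $x$ satisfies $x^\top A_Fx\le x^\top A_0x+\negl$, and $A_F$ has a $t^{-5}$-net.
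\end{lemma}
\begin{proof}
Apply Lemma~\ref{hash} to agents $(v,i)$ and items $(v,u,i)$ of cost $\one[h_i(v)=h_i(u)]/(\ell D)$ and mean $1/(\ell\Delta)$. The tests $\one_C(v)$ and $x_vx_u$ give the first two claims.

In the first stage of that lemma, put $L=\sqrt{k_1}=\Delta^{\Omega(1)}$ and allow only seeds with this property: every nonempty $S$ with $|S|\le L$ has a vertex that shares its first digit with another vertex of $S$ for at most $8\Lambda$ indices. If a set of size $s$ fails, at least $4\Lambda s$ of its $\ell s$ digits repeat an earlier digit with the same index. These digits are independent since $\ell L\le p$, so failure has probability at most $\binom{\ell s}{4\Lambda s}(L/k_1)^{4\Lambda s}\le n^{-4s}$. Thus almost all seeds are allowed, and the proof of Lemma~\ref{hash} is unaffected.

Any $S\subseteq F$ with $|S|\le L$ can now be ordered so that each vertex conflicts with later ones at no more than $8\Lambda$ indices. The upper triangle of $A_F[S]$ has row sums at most $8\Lambda t^2/\ell$ and column sums at most $t$. With $\delta=t^{-5}$, this gives
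\[\|A_F[S]\|\le2\sqrt{8\Lambda t^3/\ell}\le(\delta/2)\,\ell^{-1/4}.\]
Let $j$ be the largest integer with $2\ell^{4j}\le L$. Degrees in the conflict graph are at most $\ell^4$, so closed walks of length $2j$ from a vertex stay in a ball of at most $L$ vertices. Hence $\operatorname{tr}A_F^{2j}\le n(\delta/2)^{2j}\ell^{-j/2}$. At most $n\ell^{-j/2}\le n(2\ell^4/L)^{1/8}=\negl$ eigenvalues exceed $\delta/2$ in absolute value, and Lemma~\ref{net} applies.
\end{proof}

\section{Coloring Small Sets and Thin Sets}\label{sec:thin}
\subsection{Small Sets}
The following lemma will color the postponed vertices.

\begin{lemma}\label{cleanup}
For constant $c>0$, a proper partial $(\Delta+1)$-coloring with at most $n\Delta^{-c}$ uncolored vertices can be completed in $O_c(1)$ passes.
\end{lemma}
\begin{proof}
It suffices to shrink the uncolored set $U$ by a factor $\Delta^{\Omega(c)}$ in $O_c(1)$ passes. Once $|U|\le n/\Delta$, we store all edges incident to $U$ and finish greedily.

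Let $\kappa=\lfloor\Delta^{c/8}\rfloor$ and $\eps=1/\kappa$. Split the palette recursively into at most $\kappa$ nearly equal parts, reaching single colors at depth $r=O_c(1)$. Each \emph{active} vertex $v$ holds a part $P$ at the current depth. Let $s(v)$ be $|P|$ minus the number of its neighbors already colored from $P$, and let $d(v)$ count its active neighbors holding $P$. Initially all of $U$ is active and $s(v)\ge d(v)+1$. We keep $d(v)<s(v)$, so at depth $r$ every active vertex can take its color.

Each step chooses among $2^{\Ot(|U|)}$ possible updates, in each of which the new values $s'(v)\ge\eps^2s(v)$ are known. Suppose some update has $d'(v)\le\alpha s'(v)$ for all $v$. Apply Proposition~\ref{summary} with $\eta=\eps^4$ to the ordered pairs $(v,u)$ counted by $d(v)$, weighted by $1/s(v)$, with one function for each update and each choice of a sign for every $v$. This uses $\Ot(|U|\kappa^8)$ bits and estimates the values $d'(v)/s(v)$ with total error at most $\eps^4|U|$, for every update. So we can find an update with $\sum_v(d'(v)-\alpha s'(v))^+/s(v)\le2\eps^4|U|$. At most $2\eps|U|$ vertices then have $d'(v)>(\alpha+\eps)s'(v)$. We identify them in another pass and deactivate them.

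The first update only deactivates at most $2\sqrt{\eps'}|U|$ vertices, where $\eps'=5r\eps$. Here $\alpha=1-\eps'$ is achievable. Vertices with $d(v)+1\le1/\eps'$ satisfy the bound already, and sampling at rate $\sqrt{\eps'}$ works for all others by Proposition~\ref{tail}.

Each later update descends one level. Suppose $d(v)\le\alpha_0s(v)$ for all active $v$. In one pass, compute the value $s_a(v)$ for each subpart $a$, and allow $a$ if $s_a(v)\ge\eps^2s(v)$. The allowed values sum to at least $(1-\eps)s(v)$. Put $\alpha=\alpha_0/(1-\eps)$, and consider an allowed choice minimizing the number of edges within subparts minus $\alpha\sum_vs'(v)$. Let $d_a(v)$ count the neighbors of $v$ that choose $a$. Each vertex minimizes $d_a(v)-\alpha s_a(v)$ over its allowed subparts, and these numbers have nonpositive sum. Hence $\alpha$ is achievable.

The ratio starts at $1-5r\eps+\eps$ and grows by at most $3\eps$ per level, so it stays below $1$. Only $O_c(\sqrt\eps)|U|$ vertices are deactivated.
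\end{proof}

\subsection{Thin Sets}\label{sec:thinsub}
\begin{definition}
A set $F$ is \emph{$t$-thin} if $e(S,S)\le\Delta(t^{-6}|S|+\negl)$ for every $S\subseteq F$.
\end{definition}

\begin{lemma}\label{criterion}
For mild $t\ge\Lambda$ and a set $Y$, one pass and $\Ot(n+|Y|t^{12})$ bits give a compact family $\CC$ with the following property. If $F\subseteq Y$ satisfies $|F\cap C|\le t^{-13}|C|+\negl$ for all $C\in\CC$, then $F$ is $t$-thin.
\end{lemma}
\begin{proof}
Take the containers for $A_0$ with $\theta=t^{-6}/2$ and $\delta=\theta/6$. Let $S$ be the largest subset of $F$ inducing minimum degree at least $\theta\Delta$. By Lemma~\ref{container}, either $|S|$ is negligible or $|S|/2\le|F\cap C|\le256|S|/t+\negl$, and again $|S|$ is negligible. Removing the other vertices in order of peeling shows that $e(S',S')\le2\theta\Delta|S'|+2\Delta|S|$ for all $S'\subseteq F$.
\end{proof}

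A thin set of light vertices has two ways to be colored: from its lists, or by a new hash function. We show that almost no vertex can fail at both.

\begin{lemma}\label{lightthin}
Suppose $F$ is $t$-thin and consists of light vertices of a $t$-system from Lemma~\ref{system}. In $O(1)$ passes and $\Ot(n+|F|t^{122})$ bits, we can color $F$ with $O(\Delta/t)$ colors, postponing negligibly many vertices.
\end{lemma}
\begin{proof}
Store $A_F$, and take its containers with $\theta=1/t$ and $\delta=t^{-5}$. Let $k'\in[\Delta/t,2\Delta/t)$ be a power of two. Choose $h:F\to[k']$, and let $K$ be the graph of its monochromatic edges. By thinness, testing $h$ ensures that every container $C$, and also $C=F$, satisfies
\[e_K(C,F)\le2t|C|+\negl,\qquad e_K(C,C)\le t^{-5}|C|+\negl.\]
Store $K$, and call a vertex \emph{crowded} if its degree in $K$ exceeds $t^6$. Starting from $S=F$, repeatedly remove a vertex $v$ such that either (i) $(A_F\one_S)_v<1/t$, or (ii) $v$ is uncrowded and has no uncrowded $K$-neighbor in $S$.

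The vertices removed by (ii) are properly colored by $h$. Each vertex removed by (i) has at least $\ell/2$ usable indices $i$ with at most $4D/t$ later $H_i$-neighbors. Let it pick one at random. The expected number of these neighbors picking the same index is at most $8D/(t\ell)$, and with high probability no vertex has more than twice that. Each of the $\ell k$ classes $(i,h_i(v))$ can then be colored greedily with $17D/(t\ell)$ new colors, for $17\Delta/t$ in total.

It remains to show that the final $S$ is negligible. Otherwise, some container has $|C|\le16t^4|S|$ and $|S\setminus C|\le16t^{-8}|S|$. Every vertex of $S$ is outside $C$, is a $K$-neighbor of an uncrowded vertex of $S\setminus C$, is a crowded vertex of $C$, or is non-isolated in $K[C]$. Therefore
\[|S|\le(1+t^6)|S\setminus C|+t^{-6}e_K(C,F)+e_K(C,C)\le O(|S|/t)+\negl.\qedhere\]
\end{proof}

We remove the lightness assumption by trying all values of $t$ simultaneously.

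\begin{lemma}\label{thin}
Let $t_0\ge\Lambda$ be a polylogarithmic integer. A $t_0$-thin set $F$ can be colored with $O(\Delta/t_0)$ colors in $O(1)$ passes, postponing at most $n\Delta^{-\zeta}$ vertices.
\end{lemma}
\begin{proof}
Do the following in parallel for $t=t_0,2t_0,4t_0,\dots$, up to the first value exceeding $\Delta^\zeta$. Starting from $F$, repeatedly compute a $t$-system on the current set and keep only the vertices that are not light. After $r$ repetitions, any tested set $C$ retains at most $(2/t)^r|C|+\negl$ vertices. Thus $O(1)$ repetitions reduce the size to $n(2t)^{-122}$. We can now afford Lemma~\ref{criterion} with parameter $2t$. After $O(1)$ more repetitions, tested against its family, the remaining set $Y_t$ is $2t$-thin.

Postpone the last set $Y_t$, and put $Y_{t_0/2}=F$. For any other $v\in F$, take the least $t$ with $v\notin Y_t$. Then $v\in Y_{t/2}$, and $v$ is light in one of the $O(1)$ systems for $t$. This partitions the remaining vertices into $O(1)$ sets per value of $t$, each satisfying Lemma~\ref{lightthin} within $\Ot(n)$ bits. Color them in parallel with disjoint palettes, of total size $\sum_tO(\Delta/t)=O(\Delta/t_0)$.
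\end{proof}

\section{Coloring Graphs without Near-Cliques}
\subsection{Matching the Spectral Radius}\label{sec:spectral}
Call $U$ \emph{$\lambda$-bounded} if $x^\top A_0x\le\lambda\|x\|^2+\negl$ for all $x\in[0,1]^U$.

\begin{lemma}\label{spectral}
Let $U$ be $\lambda$-bounded, where $\frac12\le\lambda\le1$, and let $\CC$ be a compact family of its subsets. Let $\eps=1/t$ for a polylogarithmic integer $t\ge\Lambda$. In $O(1)$ passes we can color part of $U$ with $(\lambda+2\eps)\Delta$ colors so that each $C\in\CC$ has at most $O(\eps)|C|+\negl$ uncolored vertices.
\end{lemma}
\begin{proof}
Compute a $t^{-5}$-net for $A_0$. Compute a $t$-system on $U$, with light set $U_1$ and matrix $A_1=A_{U_1}$. Then compute a second one on $U_1$, with light set $U_2$ and matrix $A_2$. Extend both matrices by zero. Both systems are tested against $\CC$ and against vectors specified below. Each $C$ has at most $4\eps|C|+\negl$ vertices outside $U_2$. We prove that the stored conflicts admit the required coloring.

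\medskip\noindent\textbf{Fractional colorings.}
A \emph{plan} consists of a system $j\in\{1,2\}$ and vectors $\sigma>0$ and $0\le x\le3t\sigma$. If $v\in U_2$ and $i$ is usable for $v$ in that system, put
\[L_i(v)=(H_ix)_v/D+\eps^2\sigma_v,\qquad z_i(v)=x_v/L_i(v)\le3t^3.\]
Otherwise put $z_i(v)=0$. By Cauchy--Schwarz, $z=\frac1\ell\sum_iz_i$ satisfies
\begin{equation}\label{eq:z}
z(v)\ge(1-\eps)^2\frac{x_v}{(A_jx)_v+\eps^2\sigma_v}\qquad(v\in U_2).
\end{equation}
We claim that, for some distribution on plans, the mean $\bar z$ satisfies
\begin{equation}\label{eq:cover}
\sum_{v\in C\cap U_2}(1-\lambda\bar z(v))^+\le O(\eps)|C|+\negl\qquad(C\in\CC).
\end{equation}

\noindent\textbf{Rounding.}
Assume~\eqref{eq:cover}. By sampling, we may take the distribution to be uniform on $M=t^{10}$ plans, changing each $\bar z(v)$ by at most $\eps$. Put $\tau=\lambda/(M\ell)$. Each vertex independently picks at most one pair (plan, index $i$), each with probability $\tau z_i(v)$, scaled down if these sum to more than $1$. With high probability, at most $O(\eps)|C|+\negl$ vertices of each $C$ pick nothing.

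Fix a pair and a vertex $v$ that may pick it. Sum $\min\{L_i(u)/L_i(v),2\}$ over its $H_i$-neighbors $u$ that pick this pair. The mean is at most $\tau(H_ix)_v/L_i(v)\le\tau D$, and $\tau D\ge t^{30}/2$. So with high probability all these sums are at most $(1+\eps)\tau D$. Since $\min\{y,2\}+\min\{1/y,2\}\ge2$, every subgraph of $H_i$ on the vertices picking this pair has average degree at most $(1+\eps)\tau D$. Giving each pair and each value of $h_i$ its own palette uses at most $M\ell k((1+\eps)\tau D+1)\le(\lambda+2\eps)\Delta$ colors.

\medskip\noindent\textbf{The dual problem.}
To prove~\eqref{eq:cover}, we use the minimax theorem. Take any distribution on pairs $(C,S)$ with $C\in\CC$ and $S\subseteq C\cap U_2$, and put $w=\E\one_S$ and $\omega=\E\one_C$. It suffices to find a plan with
\begin{equation}\label{eq:dual}
\sum_vw_v(1-\lambda z(v))\le O(\eps)\sum_v\omega_v+\negl.
\end{equation}
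By sampling, $\omega$ is within $\eta$ in every coordinate of an average of $\lceil\Lambda\eta^{-2}\rceil$ indicators from $\CC$. Choose $\eta=\Delta^{-\Omega(1)}$ so that these averages form a compact family. Adding $2\eta$, taking square roots and rounding up to powers of two gives a vector $\sigma$, from a compact family, with $\omega<\sigma^2\le4\omega+12\eta$. Operations on vectors are coordinatewise.

Let $W=\|\sigma\|^2$. If $W$ is negligible, \eqref{eq:dual} is trivial. So we may assume that $W$ exceeds the negligible errors below by any polylogarithmic factor. For the rest of the proof, $\E$, inner products and norms use the probability weights $\sigma_v^2/W$. Put
\[\psi=w/\sigma^2\in[0,1],\qquad\psi^+=\psi+\eps,\qquad B_j\xi=A_j(\sigma\xi)/\sigma.\]
Each $B_j$ is self-adjoint of norm at most $t$. For $j\in\{0,1\}$ and $0\le\xi\le6t$, rescaling the net of $A_j$ gives a function $g$ with $\|B_j\xi-g\|\le12t^{-4}$. Call the rescaled net members of norm at most $7t^2$ the functions of \emph{type $j$}.

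\medskip\noindent\textbf{Two models of the weights.}
A \emph{probe} is a function $T$ of norm at most $t^4$, which may depend on a current function $\phi$. Start from $\phi=1$. While some probe has $|\ip{\psi^+-\phi}{T}|>\eps$, add $\pm\eps t^{-8}T$ to $\phi$, with the sign of this inner product, and clip to $[\eps,2]$. Each step reduces $\|\psi^+-\phi\|^2$ by $\Omega(t^{-10})$, even after rounding to $O(\Lambda)$ bits. After $O(t^{10})$ steps, therefore, $|\ip{\psi^+-\phi}T|\le\eps$ for every probe. We run this process twice.
\begin{itemize}[nosep]
\item The probes $1$ and $g/\sqrt\phi$, with $g$ of type $0$, produce $\phi_0$. Put $\rho=\sqrt{\phi_0}$.
\item The probes $g/\rho$, with $g$ of type $0$, and $g\rho/\phi$, with $g$ of type $1$, produce $\phi_1$.
\end{itemize}
Define
\[\xi_1=\psi^+\rho/\phi_1,\qquad\xi_2=\phi_1/\rho.\]
Both are at most $3t$, and $\xi_1\xi_2=\psi^+$.

The models are determined by $\sigma$ and the sequences of probes and signs. Hence, over all possible $w$ and $\omega$, the vectors $\sigma\rho$ lie in a compact family available before the first system is computed. Likewise, the vectors $\sigma\xi_2$ lie in one available before the second. These, scaled into $[0,1]$, are the vectors we test. Thus
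\[\ip\rho{B_1\rho}\le\ip\rho{B_0\rho}+\eps,\qquad\ip{\xi_2}{B_2\xi_2}\le\ip{\xi_2}{B_0\xi_2}+\eps.\]
Approximating the second arguments below by functions of types $1$ and $0$, the probes give
\begin{align*}
\ip{\xi_1}{B_1\xi_1}-\ip\rho{B_1\rho}&=\ip{(\psi^+-\phi_1)\rho/\phi_1}{B_1(\xi_1+\rho)}\le2\eps,\\
\ip{\xi_2}{B_0\xi_2}-\ip\rho{B_0\rho}&=\ip{(\phi_1-\phi_0)/\rho}{B_0(\xi_2+\rho)}\le3\eps.
\end{align*}
As $U$ is $\lambda$-bounded, $\ip\rho{B_0\rho}\le\lambda\E\phi_0+\eps\le\lambda\E\psi+3\eps$. We conclude that $\ip{\xi_j}{B_j\xi_j}\le\lambda\E\psi+O(\eps)$ for both $j$.

Finally, put $y_j=B_j\xi_j+\eps^2$. The inequality of arithmetic and geometric means gives $\lambda\psi\xi_j/y_j\ge2\sqrt\psi\,\xi_j-\xi_jy_j/\lambda$ and $\xi_1+\xi_2\ge2\sqrt\psi$. Therefore
\[\frac12\sum_{j=1}^2\E\Big[\frac{\lambda\psi\xi_j}{y_j}\Big]\ge2\E\psi-\E\psi-O(\eps).\]
By~\eqref{eq:z}, one of the two plans $x=\sigma\xi_j$ satisfies~\eqref{eq:dual}.
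\end{proof}

\subsection{Saving Colors}\label{sec:gain}
Let $\eps_0=\Lambda^{-20}$ and $\eps_1=\eps_0^2/3$. A \emph{near-clique} is a set $K$ with $|K|\le\Delta$ and $e(K,K)\ge(1-\eps_1)\Delta^2$. Let $U$ contain no near-clique. We will spend $\beta\Delta$ colors to lower its spectral bound by more than $\beta$. Set
\[\eps=\eps_1/\Lambda^2,\qquad\gamma=\eps^3/\Lambda^2,\qquad D=\Delta/2^d\in[\Lambda^2/\gamma,2\Lambda^2/\gamma),\qquad\beta=3d/D,\]
where $d\le\Lambda$ is an integer. Note that $\beta=o(\gamma)$. Here $e$ and $A_0$ refer to the graph on $U$ at the start. Take a $\beta^2$-net for $A_0$, clip its vectors to $[0,1]$, and let $\CC$ consist of $U$, their level sets, and the complements. A set $C$ is \emph{closed} if $e(C,U\setminus C)\le\eps\Delta|C|$.

We store $3d$ \emph{cell graphs}. In each, one or two copies of every vertex are placed in cells. Two copies are joined if they share a cell and their vertices are adjacent.

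\medskip\noindent\textbf{Residents.}
Choose $h:U\to\{0,1\}^d$. For $J\subseteq[d]$, let $G_J$ consist of the edges whose endpoints agree outside $J$. For $J$ of the form $\emptyset$, $\{i\}$ or $[i]$, test the costs $\one[vu\in G_J]/(2^{|J|}D)$, of mean $1/\Delta$, on all products $C\times C'$ from $\CC$. Store $G_\emptyset$, of \emph{nominal degree} $D$, and each $G_{\{i\}}$, of nominal degree $2D$. Later postponements do not alter these stored graphs.

Call a vertex \emph{regular} if its degree in each of these $d+1$ graphs is within a factor $1\pm\eps$ of nominal. It then has at most $D'=(1+3\eps)D$ neighbors in either half of its $G_{\{i\}}$-cell. Let $P_i$ be the adjacency matrix of $G_{\{i\}}$ on regular vertices, divided by $2D'$. It is symmetric, with row sums at most $1$. Put
\[(i_1,\dots,i_{2d})=(1,\dots,d,d,\dots,1),\qquad J_j=\{i_1,\dots,i_j\},\qquad\pi_j=P_{i_1}\cdots P_{i_j}.\]
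The walk $\pi_j(v,\cdot)$ changes only coordinates in $J_j$. By induction, before step $j$ each $G_{\{i_j\}}$-cell has mass at most $2^{1-|J_j|}$, and after it each half has mass at most $2^{-|J_j|}$. In particular,
\begin{equation}\label{eq:walk}
\pi_j(v,u)\le2^{-|J_j|}/D.
\end{equation}

\noindent\textbf{Visitors.}
Choose a second map $h':U\to\{0,1\}^d$. For $2\le j\le2d$, the graph $H^j$ has the cells of $G_{\{i_j\}}$ and two copies of each $v$. Its \emph{resident} sits at $h(v)$. Its \emph{visitor} sits at the string equal to $h'(v)$ on $J_j$ and to $h(v)$ elsewhere. The nominal degree is $4D$. We test $h'$ on all products $C\times C'$ with the following costs for each ordered edge $(v,u)$:
\begin{itemize}[nosep]
\item $1/D$ for each pair of their copies that shares a cell, other than the two residents;
\item $2^{|J_j|-1}\pi_{j-1}(v,u)$, and separately $2^{|J_j|-1}\pi_j(v,u)$, if $v$ visits the cell where $u$ resides.
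\end{itemize}
Each of these events has probability $2^{1-|J_j|}\one[vu\in G_{J_j}]$. So the last two costs have means $\pi_{j-1}(v,u)$ and $\pi_j(v,u)$. Combining the tests of $h$ and $h'$, every cell graph $H$ with $\kappa$ copies per vertex and nominal degree $m$ satisfies
\begin{equation}\label{eq:cell}
e_H(C,C')\le\kappa m\big(e(C,C')/\Delta+\negl\big).
\end{equation}
In particular, we can store it. For $H^j$, the bound remains true if we also add $D\tilde f_z$ for the items of the first kind on edges deleted while choosing $h'$.

\emph{Prune} each cell graph by discarding copies of degree above $3m$. A path $xyy'$ is \emph{open} if $x$ and $y'$ are distinct and non-adjacent. A vertex is \emph{tidy} if, in every cell graph, each of its copies has degree $(1\pm\eps)m$ before pruning and starts at most $\eps D^2$ open paths afterwards.

\begin{lemma}\label{untidy}
Every closed $C\in\CC$ has at least $\eps|C|-\negl$ untidy vertices.
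\end{lemma}
\begin{proof}
We may assume that $|C|$ dwarfs the negligible errors. Suppose the tidy vertices $C_0\subseteq C$ number at least $(1-\eps)|C|$. In each cell graph they use all but an $O(\eps)$ fraction of the total degree that~\eqref{eq:cell} allows for $C$. Since $C$ is closed, only $O(\eps)D|C|$ of this total, including the items on deleted edges, comes from pairs not both in $C_0$.

Let $a_j=\sum_{v\in C}\sum_{u\in N(v)}\pi_j(v,u)$, with neighborhoods taken just before $h'$ is chosen. By the preceding paragraph, $a_1\ge(1-O(\eps))|C|$. We show that $a_{j-1}-a_j=O(\eps)|C|$ for each $j\ge2$.

For $v\in C_0$, let $N^*(v)$ be its neighbors in $C_0$ residing in the cell it visits in $H^j$. By~\eqref{eq:walk}, $2^{|J_j|-1}\pi_{j-1}(v,u)\le1/D$. This cost is thus dominated by the item of the first kind with the same agent, and pairs not both in $C_0$ contribute only $O(\eps)|C|$ to it. The two-sided bound in Lemma~\ref{hash} now gives
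\begin{align*}
a_{j-1}-a_j&\le O(\eps)|C|+2^{|J_j|-1}\sum_{v\in C_0}\sum_{u\in N^*(v)}\big(\pi_{j-1}(v,u)-\pi_j(v,u)\big)\\
&\le O(\eps)|C|+\frac1D\sum_{v\in C_0}\sum_{u\in N^*(v)}\Big(1-\sum_{u'\in N^*(v)}P_{i_j}(u,u')\Big).
\end{align*}
The last bracket is at most $4\eps$ plus $1/(2D)$ times the number of $G_{\{i_j\}}$-neighbors $u'$ of $u$ outside $N^*(v)$. There are $O(\eps)D^2|C|$ such triples $(v,u,u')$ with $u'\notin C_0$, because each $u\in C_0$ has $O(D)$ visiting neighbors. Those with $u'\in C_0$ are open paths from the visitor of $v$, so there are at most $\eps D^2|C|$. This proves the bound, and hence $a_{2d}\ge(1-O(d\eps))|C|$.

Now write $\pi_{2d}=TT^\top$ with $T=P_1\cdots P_d$. Each column $\tau$ of $T$ has sum at most $1$, and entries at most $1/\Delta$ by~\eqref{eq:walk}. It satisfies $\sum_v\sum_{u\in N(v)}\tau_v\tau_u\le1-\eps_1/3$. Indeed, otherwise some neighborhood $K$ has $\tau$-mass above $1-\eps_1/3$. Restricting the sum to $K$ would give $e(K,K)/\Delta^2\ge1-\eps_1$, a near-clique.

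Columns indexed by $C$ therefore contribute at most $(1-\eps_1/3)|C|$ to $a_{2d}$. The others contribute at most
\[\one_C^\top T\one_{U\setminus C}\le\sum_{i=1}^d\one_C^\top P_i\one_{U\setminus C}=O(d\eps)|C|,\]
since a walk leaving $C$ must do so at some step, and all row and column sums are at most $1$. As $d\eps=o(\eps_1)$, this is a contradiction.
\end{proof}

\begin{lemma}\label{gain}
We can color part of $U$ with $\beta\Delta$ colors so that the uncolored set $U'$ is $(1-\beta-\beta\gamma/5)$-bounded.
\end{lemma}
\begin{proof}
A \emph{run} on a pruned cell graph orders its copies by independent random times. A copy is a \emph{leader} if it comes first in its closed neighborhood. Select all leaders, and every copy whose only earlier neighbor is adjacent to a leader. The greedy algorithm would select all these copies, so they form an independent set. Give them one new color per cell.

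A surviving copy $x$ is a leader with probability at least $1/(\deg x+1)$. An open path $xyy'$ adds $\Omega(m^{-3})$ to its selection probability: ask that $y'$ come first in the union of the three closed neighborhoods, and that $y,x$ come first and second in that of $x$. These events are disjoint. Using $1/s=2-s+(1-s)^2/s$, every copy is selected with probability at least
\begin{equation}\label{eq:select}
\frac1m\Big(2-\frac{\deg x+1}m+\Omega(\eps^2)\cdot\one[x\text{ violates tidiness}]\Big).
\end{equation}
Degrees here are taken before pruning, and the bound is negative for pruned copies.

Make one run on $G_\emptyset$ and two on every other cell graph. Each graph uses $2^d$ colors, for a total of $\beta\Delta$, and the factors $1/m$ sum to $\beta$ over all runs and copies of a vertex. Different runs are independent. Two copies of a vertex are both selected in one run with probability at most $16$ times the product of their probabilities, as is seen by looking at disjoint halves of their neighborhoods. Reduce each event to probability at most $3/m$ with an independent coin, preserving~\eqref{eq:select}. Inclusion--exclusion then loses $O(\beta^2)$ per vertex.

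Each random time affects only polylogarithmically many vertices. So by~\eqref{eq:cell}, Lemma~\ref{untidy} and Proposition~\ref{tail}, some outcome satisfies, for all $C\in\CC$,
\begin{equation}\label{eq:left}
|U'\cap C|\le\big(1-\beta-\beta\gamma\cdot\one[C\text{ closed}]+O(\beta^2)\big)|C|+\negl.
\end{equation}
For $g$ in the net, let $C_\theta=\{v:g_v^2>\theta\}$. Then $\|g\one_{U'}\|^2=\int_0^1|U'\cap C_\theta|\,d\theta$ and $\|g\|^2=\int_0^1|C_\theta|\,d\theta$.

Let $x\in[0,1]^{U'}$ and $f=A_0x$. We may assume that $\|x\|^2$ dwarfs the negligible errors and that $x^\top f\ge(1-2\beta)\|x\|^2$. Approximating $A_0f$ from the net and integrating~\eqref{eq:left},
\[\|f\|^2\le\|x\|\,\|(A_0f)\one_{U'}\|\le(1-\beta/2+O(\beta^2))\|x\|\,\|f\|.\]
Next let $g$ approximate $f$. Then $\|g-x\|^2=O(\beta)\|x\|^2$, so $g^\top(I-A_0)g=O(\beta)\|g\|^2$. By Cauchy--Schwarz,
\[\int_0^1e(C_\theta,U\setminus C_\theta)\,d\theta=\sum_{\text{edges }uv}|g_u^2-g_v^2|=O(\sqrt\beta)\Delta\|g\|^2.\]
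Since $\sqrt\beta=o(\eps)$, closed sets account for at least half of $\int|C_\theta|\,d\theta$. Hence $\|f\one_{U'}\|\le(1-\beta/2-\beta\gamma/4+O(\beta^2))\|f\|$. The lemma follows from $x^\top f\le\|x\|\,\|f\one_{U'}\|$.
\end{proof}

\begin{lemma}\label{sparse}
A set containing no near-clique can be colored with $(1-\Lambda^{-O(1)})\Delta$ colors in $O(1)$ passes, postponing $O(n\Delta^{-\zeta})$ vertices.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{gain}. Let $t_0=\lceil\Lambda/(\beta\gamma)\rceil$, and apply Lemma~\ref{spectral} to $U'$ with $t=t_0^{14}$ and the family of Lemma~\ref{criterion} for $t_0$. What remains is $t_0$-thin, so Lemma~\ref{thin} colors it. The three palettes have total size at most $(1-\beta\gamma/5+O(1/t_0))\Delta\le(1-\beta\gamma/10)\Delta$.
\end{proof}

\section{Offering Colors to Near-Cliques}\label{sec:dense}
\subsection{Clusters}
\begin{lemma}\label{clusters}
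In $O(1)$ passes we can find disjoint \emph{clusters} $Q$ that together meet every near-clique. Each has $|Q|\le\Delta$ and induces minimum degree at least $(1-2\eps_0)\Delta$. We can also find $\lfloor2a_Q\rfloor$ disjoint non-adjacent pairs in each $Q$, where $a_Q$ is the average degree in the complement of $G[Q]$.
\end{lemma}
\begin{proof}
Proposition~\ref{sparsifier} estimates $e(K,K)$ within $\eps_1\Delta^2$ whenever $|K|\le\Delta$. Among such sets with estimate at least $(1-2\eps_1)\Delta^2$, choose a maximal family with pairwise intersections at most $\Delta/2$. For each chosen $K$, let $Q$ consist of its vertices with at least $(1-\eps_0)\Delta$ neighbors in $K$.

Since $e(K,K)\ge(1-\eps_0^2)\Delta^2$, we have $|K\setminus Q|\le\eps_0\Delta$, which gives the degree bound. A vertex in two clusters would force an intersection of size at least $(1-2\eps_0)\Delta$. So the clusters are disjoint, there are $O(n/\Delta)$ of them, and one pass finds them. By maximality, every near-clique shares more than $\Delta/2$ vertices with some $K$, and hence meets its cluster.

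While fewer than $\lfloor2a_Q\rfloor$ pairs have been found, at least $a_Q|Q|/2-8a_Q\eps_0\Delta\ge a_Q|Q|/4$ non-adjacent pairs avoid them. Number the vertices of $Q$, and partition all pairs into $|Q|$ matchings by their sum modulo $|Q|$. One pass of counting finds a matching containing at least $a_Q/4$ of these pairs, and another lists them. Eight repetitions suffice.
\end{proof}

We contract each pair to one vertex; both members will receive its color. From now on $Q$ denotes the contracted cluster. Every vertex has at most $4\eps_0\Delta$ edges leaving its cluster.

We will \emph{offer} colors to cluster vertices. Offers are \emph{consistent} if no vertex is offered a color that a neighbor outside its cluster has or is offered. Given consistent offers, each cluster can independently match its vertices to distinct colors.

We write $\err$ for nonnegative quantities whose sum over all clusters is negligible. For example, $O(\sqrt{\Delta\Lambda})$ is such a quantity. Unions of clusters form a compact family. Testing against it ensures that a cost charged to each cluster is at most its mean plus $\err$: consider the union of the clusters whose cost exceeds its mean. All positions chosen below are tested in this way on the costs mentioned.

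\subsection{Making Offers}
From here on, $\ell=\Lambda^3$, and $m$ is the power of two in $[\Delta\Lambda^{-7},2\Delta\Lambda^{-7})$.

\begin{lemma}\label{template}
For $m/2\le b\le a\le2\Delta$, there is a \emph{template} of $a$ lists, each with $\ell$ entries from $[b]$, such that for every nonempty set $S$ of lists and every $T\subseteq[b]$:
\begin{enumerate}[label=(\roman*),nosep]
\item if $|T|\le\min\{\Lambda|S|,b/100\}$, fewer than half of the entries of $S$ lie in $T$;
\item if $|S|,|T|\ge b/\Lambda$, at least $\ell b/(2\Lambda^2)$ entries of $S$ lie in $T$;
\item each element of $[b]$ occurs at most $2a\ell/b$ times in total.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all entries at random. For $|S|=s$, there are $2^{O(\Lambda^2s)}$ pairs in (i), each failing with probability at most $2^{\ell s}100^{-\ell s/2}$. For (ii), it suffices to take $|S|=|T|=s=\lceil b/\Lambda\rceil$. There are $2^{O(\Lambda s)}$ pairs, each failing with probability at most $e^{-\ell s/(8\Lambda)}$. Part (iii) is a Chernoff bound.
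\end{proof}

Suppose each cluster has a \emph{pool} $X_Q$ of $m$ vertices, and some vertices have fixed colors. For a cluster $Q$, let $mW_c$ count the edges from $X_Q$ to vertices outside $Q$ with fixed color $c$. Let $mg^*$ count the edges from $X_Q$ to the other pools.

\begin{lemma}\label{fill}
Let $P$ be a set of at most $4m$ colors. In $O(1)$ passes we can make consistent offers from $P$ to the pools, $O(\ell)$ per vertex, and declare at most
\[\sum_{c\in P}\min\{1,W_c,16W_c^2\}+O(\ell^2)g^*+\err\]
colors \emph{lost} for $Q$, so that every set $T\subseteq P$ of at most $m/200$ other colors is offered to at least $|T|$ vertices of $X_Q$.
\end{lemma}
\begin{proof}
Measure all $W_c$, using $O(n)$ counters. An offer is \emph{blocked} if a neighbor outside the cluster has that fixed color. Blocked offers are discarded, and colors with $W_c>1$ are lost.

At most $64\eps_0\Delta\le m/2$ colors have $1/16<W_c\le1$. Treat $X_Q$ as a block, and offer these colors to the vertices in its first positions, one each. A color is lost if its offer is blocked. The mean number of blocking edges is the sum of these $W_c$.

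The last $m/2$ positions form a smaller pool. For the remaining colors we make two attempts. In each, we assign new positions to this pool, again as a block, and offer each color to the positions on its own list in a template with $a=4m$ and $b=m/2$. A color \emph{fails} if more than half its entries are blocked. Failure is bounded by the linear cost that counts each pair of an entry and an edge blocking it with weight $2/\ell$. This cost has mean at most $4W_c$.

In the first attempt, weight this cost by $W_c$. The failed colors then satisfy $\sum_{\text{failed}}W_c\le4\sum W_c^2+\err$, where the second sum is over $W_c\le1/16$. Only they take part in the second attempt, so at most $16\sum W_c^2+\err$ fail twice and are lost.

Finally, if the same color is offered across an edge between pools, discard both offers and declare it lost for both clusters. Every vertex has $O(\ell)$ offers by (iii), and receives a given color $O(\ell/m)$ times in expectation. At each of the three choices of positions, an edge thus creates $O(\ell^2/m)$ new clashes in expectation. This costs $O(\ell^2)g^*+\err$ colors.

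The colors of $T$ with $W_c>1/16$ have private vertices outside the smaller pool. At least half of the others succeeded in the same attempt. By (i), these alone are offered to at least as many vertices as there are colors of $T$ with $W_c\le1/16$.
\end{proof}

If the fixed coloring uses few colors, we can make its effect much smaller.

\begin{lemma}\label{split}
Suppose some cluster vertices are properly colored with $k\le\Delta$ colors, and $X_Q$ has $mg'$ edges to other clusters. In one pass we can refine this coloring into one with at most $2^{250}k$ colors for which $\sum_c\min\{1,16W_c^2\}\le g'/10+\err$.
\end{lemma}
\begin{proof}
Independently for each color class, choose $j$ uniformly from $\{2,4,\dots,2^{250}\}$, and split it by the map $v\mapsto((av+b)\bmod p)\bmod j$. Here $p$ is a random prime in $[\Lambda^2,2\Lambda^2]$ and $a,b$ are random residues. Two vertices collide with probability $1/j+o(1)\le2/j$.

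Let the class have weight $W$ for $Q$. A single vertex contributes at most $4\eps_0\Delta/m=o(1)$. Given $j$, its parts therefore contribute at most $\min\{j,32W^2/j\}+o(W)$ to the sum in expectation. Summing two geometric series, the average over $j$ is at most $23W/250+o(W)\le W/10$.

The weights sum to at most $g'$, and each class contributes $O(1)$. By Proposition~\ref{tail}, some outcome has error $O(\sqrt{\Delta\Lambda})$ for every cluster. There are only polylogarithmically many choices per class, so one pass measures the effect of every choice on every cluster.
\end{proof}

\section{A Constant-Pass Algorithm for $(\Delta+1)$-Coloring}\label{sec:main}
\subsection{The Algorithm}
\begin{theorem}\label{main}
There are absolute constants $p$ and $c$, and a deterministic algorithm with the following guarantee. Given the edges of an $n$-vertex simple graph of maximum degree $\Delta$ in arbitrary order, it outputs a proper $(\Delta+1)$-coloring using at most $p$ passes and $O(n\log^cn)$ bits of memory.
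\end{theorem}

This formalizes Result~\ref{res}. Partition the $\Delta+1$ colors into $P_1$, $P_2$ and $R$, where
\[|P_1|=qm\ \text{ for an integer }q,\qquad3m\le|P_2|+|R|<4m,\qquad\Delta\Lambda^{-O(1)}\le|R|\le m/200,\]
and $R$ is small enough that $P_1\cup P_2$ suffices for Lemma~\ref{sparse}. Choose a polylogarithmic $t_0$ for which Lemma~\ref{thin} uses at most $|R|/2^{250}$ colors.

Let $G^*$ be the multigraph on the contracted clusters obtained by keeping all edges between clusters and replacing each cluster by a clique. Its degrees are at most $2\Delta$, its multiplicities are at most $4$, and we can generate its stream from the input.

\begin{mdframed}
\textbf{The coloring algorithm.}
\begin{enumerate}
\item Find and contract the clusters (Lemma~\ref{clusters}). Color all other vertices from $P_1\cup P_2$ (Lemma~\ref{sparse}).
\item In each cluster, take a block $N_Q$ of $(q+2)m$ uncontracted vertices. Assign positions, and split it by position into $Y_Q$, $X_Q$ and $X'_Q$, of sizes $qm$, $m$ and $m$.
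\item Treat $Y_Q$ as a block with positions $P_1$, and offer each vertex its position. Discard blocked offers. Orient the multigraph of clashes between clusters so that in-degrees and out-degrees differ by at most one, and discard the offer at the head of each clash. Discarded colors are lost for that cluster.
\item Apply Lemma~\ref{fill} to $P_2$ and the pools $X_Q$.
\item Pad each cluster to a block whose size $a\in[\Delta,2\Delta)$ is a power of two. Assign positions, and offer each vertex the list of its position in a template over $P_2$. Discard an entry if a neighbor outside the cluster has that color, or is offered it now or earlier. A vertex \emph{succeeds} if at least half its entries remain. Repeat $O(1)$ times for the vertices that have not succeeded.
\item Color the remaining vertices in $G^*$ by Lemma~\ref{thin}. Refine this coloring into $R$ by Lemma~\ref{split}, with pools $X'_Q$. Offer each of these vertices its color. Treating these colors as fixed, apply Lemma~\ref{fill} to $R$ and the pools $X'_Q$.
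\item In each cluster, color along a maximum matching between its non-postponed vertices and their offered colors. Uncolor all postponed vertices, undo the contractions, and complete the coloring by Lemma~\ref{cleanup}.
\end{enumerate}
\end{mdframed}

Step 2 is possible because a cluster has at least $(1-10\eps_0)\Delta\ge\Delta+1-m\ge(q+2)m$ uncontracted vertices. The orientation in Step 3 comes from an Euler tour. The surviving offers are consistent by construction. We verify Hall's condition in two parts, beginning with the colors.

\begin{lemma}\label{colorside}
At most $\Delta+1-|Q|+\err$ colors are lost for $Q$. Every set $T$ of other colors with $|T\cap P_2|\le m/200$ is offered to at least $|T|$ vertices of $Q$.
\end{lemma}
\begin{proof}
Averaging over $N_Q$, let $b_1$, $b_2$ and $g$ be the numbers of edges to vertices colored from $P_1$, to vertices colored from $P_2$, and to other clusters. Let $n_Q$ be the size of the cluster before contraction. A vertex with $a$ non-neighbors in the cluster has at most $\Delta+1-n_Q+a$ edges leaving it. Since $|N_Q|\ge n_Q/2$ and $|Q|=n_Q-\lfloor2a_Q\rfloor$,
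\[b_1+b_2+g\le\Delta+1-n_Q+2a_Q\le\Delta+2-|Q|.\]
Testing in Step 2 ensures that these three averages, taken over any of the three parts, exceed $b_1,b_2,g$ by at most $\err$. It also gives $g^*\le gm/|N_Q|+\err=O(g\Lambda^{-7})+\err$ for both kinds of pools.

In Step 3, a relevant edge blocks an offer or causes a clash with probability $1/|Y_Q|$. So $Q$ has at most $b_1+\err$ blocked offers and $g+\err$ clashes. In particular, all clashes can be stored. The cluster loses at most $b_1+g/2+\err$ colors here. Step 4 loses at most $b_2+O(g/\Lambda)+\err$, and Step 6 at most $g/10+O(g/\Lambda)+\err$. The total is at most $b_1+b_2+g+\err$.

For the second claim, the colors of $T$ in $P_1$, $P_2$ and $R$ are offered to at least as many vertices in the disjoint sets $Y_Q$, $X_Q$ and $X'_Q$, respectively.
\end{proof}

\begin{lemma}\label{vertexside}
Steps 5 and 6 take $O(1)$ passes and postpone $O(n\Delta^{-\zeta})$ vertices. Apart from clusters of negligible total size, every set $S\subseteq Q$ of non-postponed vertices satisfies the following. If $|S|<|P_2|/\Lambda$, it is offered at least $|S|$ colors. Otherwise, it is offered all but fewer than $|P_2|/\Lambda$ colors of $P_2$.
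\end{lemma}
\begin{proof}
A vertex has at most $4\eps_0\Delta$ edges leaving its cluster, each leading to $O(\ell)$ colors or offers. By Lemma~\ref{template}(iii), its list contains a given color at most $2\ell/|P_2|$ times in expectation. Count the resulting coincidences, divided by $\ell$. This cost has mean $O(\eps_0\Delta\ell/m)=O(\Lambda^{-10})$, and it exceeds $1/2$ if the vertex does not succeed.

We test this cost on the current part of each set from Lemma~\ref{criterion}, applied to $G^*$ and $t_0$. Each repetition shrinks every such part by a factor of at least $\Lambda^9$, up to a negligible error. After $r=O(1)$ repetitions the remaining vertices are $t_0$-thin, as Step 6 requires.

Suppose $|S|<|P_2|/\Lambda$. Its vertices colored in Step 6 have distinct offers in $R$. Let $S'$ be the rest. At least $|S'|/r$ of them succeeded in the same repetition. By Lemma~\ref{template}(i), these alone are offered at least $|S'|$ colors of $P_2$.

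In the first repetition, at most $\ell(O(\Delta\Lambda^{-10})+\err)$ entries of $Q$ are discarded. Clusters with $\err>\Delta\Lambda^{-10}$ have negligible total size. In any other cluster, take $S$ and $T\subseteq P_2$, both of size at least $|P_2|/\Lambda$. By Lemma~\ref{template}(ii), at least $\ell\Delta\Lambda^{-9}$ entries join them, so one survives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider a cluster satisfying Lemma~\ref{vertexside}. Let $S$ be a set of its non-postponed vertices, and let $T$ be the set of colors not offered to $S$. If $|S|<|P_2|/\Lambda$, Hall's condition holds for $S$. Otherwise, $|T\cap P_2|<|P_2|/\Lambda\le m/200$. The colors of $T$ are offered only to vertices outside $S$, so Lemma~\ref{colorside} gives
\[|T|\le(|Q|-|S|)+(\Delta+1-|Q|+\err).\]
Thus $S$ is offered at least $|S|-\err$ colors. By the deficiency form of Hall's theorem, the matching in Step 7 misses at most $\err$ non-postponed vertices.

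After postponed vertices are uncolored, we have a proper partial coloring of the input. Indeed, the offers are consistent, colors within a contracted cluster are distinct, contracted pairs are non-adjacent, and only edges of postponed vertices were ever deleted. At most $O(n\Delta^{-\zeta})+\negl\le n\Delta^{-\zeta/2}$ vertices are uncolored, so Lemma~\ref{cleanup} completes the coloring. Each of the seven steps takes $O(1)$ passes and $\Ot(n)$ bits.
\end{proof}

\end{document}
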